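# A signature obstruction to non-degenerate integrability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed symplectic four-manifold carrying an integrable system with only non-degenerate singularities has non-positive signature, unless it is $\mathbb{CP}^2$. Hyperbolic singularities are allowed, and no stability or genericity is assumed. This determines all pairs of Chern numbers of such manifolds. It also gives, in every even dimension at least four, closed Kähler manifolds that carry no non-degenerate integrable system.

## 1. Introduction

Every symplectic manifold carries a smooth completely integrable system if arbitrarily degenerate singularities are allowed [Fo]. Most of the structure theory concerns non-degenerate singularities, which play the role of Morse critical points. Does every closed symplectic manifold carry a system with only such singularities? In dimension two, any Morse function will do. Symington [Sy, §4.1] asked which symplectic four-manifolds admit Lagrangian fibrations with topologically stable non-degenerate singularities.

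We use the following broad definition. A **non-degenerate fibration** of a closed symplectic manifold $(M^{2m},\omega)$ is a partition into compact connected *leaves* with this property: each leaf has a saturated neighbourhood in which the leaves are the components of the level sets of a smooth integrable system $F=(f_1,\dots,f_m)$ with only non-degenerate singular points. Every non-degenerate integrable system $M\to\mathbb R^m$ defines one.

**Previous results.** Leung and Symington [LS] classified the closed four-manifolds having such a fibration *without hyperbolic singularities*. Smith [Sm] treated a restricted class of fibrations by homologically essential tori. Zung [Z1, Z2] described the singular leaves and classified fibrations by characteristic classes, under a stability hypothesis. Hohloch and Palmer [HP] showed that some Hamiltonian circle actions extend to no non-degenerate system; this obstructs the action, not the manifold.

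Once hyperbolic singularities are allowed, surfaces of general type occur, for example products of curves. To my knowledge, no closed symplectic manifold was known to have no non-degenerate fibration.

**Theorem A.** *Let $(M,\omega)$ be a closed connected symplectic four-manifold with a non-degenerate fibration. Then either $\sigma(M)\le 0$, that is $c_1^2\le 2c_2$, or $M$ is diffeomorphic to $\mathbb{CP}^2$ and $c_1\cdot[\omega]>0$.*

So no surface of general type with positive signature carries a non-degenerate integrable system, for any symplectic form inducing its complex orientation. This includes Kodaira fibrations, fake projective planes, and simply connected examples [MT]. The inequality is sharp in the following sense.

**Corollary B.** *A pair of integers $(\chi,\sigma)$ is the Euler characteristic and signature of a closed connected four-manifold with a non-degenerate integrable system if and only if $\chi+\sigma\equiv0\pmod 4$ and either $\sigma\le0$ or $(\chi,\sigma)=(3,1)$.*

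**Theorem C.** *Let $(M^{2m},\omega)$ be closed, with $m\ge2$. Suppose that $c_1=-\kappa[\omega]$ and $p_1=\mu[\omega]^2$ in real cohomology, with $\kappa,\mu>0$. Then $M$ has no non-degenerate fibration. This applies to every compact smooth quotient of the complex ball of dimension $m\geq 2$, with its Kähler form.*

The existence question therefore has a negative answer in every dimension $2m\ge4$. We do not determine which manifolds with $\sigma\le0$ occur, and we make no claim about systems with degenerate singularities.

**Method.** The starting point is the method of Le Floch and Palmer [LP, §7]. They keep the generator $J$ of a circle action fixed, study the second integral on the reduced spaces, and vary it to force Hamiltonian–Hopf bifurcations. They use this to construct semitoric systems. We apply it to the local circle actions of an arbitrary system, to obtain an obstruction.

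The deformation makes the elliptic locus an embedded surface $E$. Then $3\sigma=E\cdot E-2n$, where $n$ counts focus-focus points. We extend the circle action near $E$ along the hyperbolic locus, and use it to distribute $E\cdot E$ among the two-dimensional faces of the base. Each share is bounded by a holonomy argument.

That last argument extends the helix technique of [KPP, LP]; see also [PRV]. It uses the idea from [LS] that focus-focus points carry non-negative curvature.

## 2. Local structure

For $u\in\mathbb R^m$, let $X_u$ be the Hamiltonian vector field of $u\cdot F$.

We use the smooth normal form theorem [El, MZ, VW]. Every point is the centre of a Darboux chart in which the $f_i$ commute with functions $q_1,\dots,q_m$. These come in blocks:

- regular, $q=\xi$;
- elliptic, $q=(x^2+y^2)/2$;
- hyperbolic, $q=xy$, with $X_q=x\partial_x-y\partial_y$;
- focus-focus, $(x_1y_2-x_2y_1,\ x_1y_1+x_2y_2)$.

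It follows that
$$dF=A\,dq, \tag{1}$$
where $A$ is a smooth invertible matrix that is constant along local leaves. For elliptic and hyperbolic blocks this is Hadamard's lemma. For a focus-focus block it holds because the block has connected levels and a smooth section. Invertibility is the non-degeneracy condition.

Normalize $F=0$ at the centre, and let $A_0$ be the value of $A$ there. Integrating (1) along paths that rescale $q$ gives
$$A=A_0+o(1),\qquad F=A_0q+o(|q|)\qquad\text{as }q\to0, \tag{2}$$
uniformly on a smaller chart. In that chart, the leaf of the centre is $\{q=0\}$.

The pairs consisting of a point and an elliptic block at that point form a closed symplectic manifold $E$, immersed with codimension two. Hyperbolic blocks give such a manifold $Y$ in the same way.

At a point of $Y$, the row $v$ of $A^{-1}$ belonging to the block is its *covector*. It is characterized up to sign by two conditions: $X_v$ vanishes at the point, and its transverse linearization is that of the block. Up to sign, it is locally constant along the intersection of $Y$ with a leaf.

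**Lemma 1** (compare [Os]). *In real cohomology, $c_1(M)$ is dual to $[E]-[Y]$, and the normal bundle of $Y$ has zero Euler class.*

*Proof.* Choose a compatible almost complex structure. The local expressions $X_{f_1}\wedge_{\mathbb C}\dots\wedge_{\mathbb C}X_{f_m}$ define a section of $\det_{\mathbb C}TM$ twisted by a real line bundle. It is nonzero at regular points, since a real basis of a Lagrangian subspace is a complex basis.

By (1), its transverse index along $E$ or $Y$ is the index of the planar field $X_q$. This is $+1$ for $E$ and $-1$ for $Y$. The other zeros have codimension at least four.

The normal bundle of $Y$ contains an unordered pair of lines, the stable and unstable directions. Hence its Euler class is torsion. ∎

From now until §9, $M$ is connected and four-dimensional. We quote two further facts.

- A leaf consists of finitely many $\mathbb R^2$-orbits, and the closure of an orbit adds only orbits of lower dimension. Two numbers are constant on a leaf: the number of elliptic blocks, and the number of focus-focus blocks plus the number of circle factors of the orbit [Z1, Propositions 3.2 and 3.5].
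- Near a closed hyperbolic orbit, the fibration is that of $(\xi,xy)$ on $T^*S^1\times\mathbb R^2$, or its quotient by $(\varphi,\xi,x,y)\mapsto(\varphi+\pi,\xi,-x,-y)$ [MZ].

So there are three kinds of singular leaves:

1. Leaves contained in $E$.
2. *Saddle leaves*, which contain a hyperbolic-hyperbolic point. All their orbits are contractible, and each has such a point in its closure.
3. Leaves whose singular set consists of hyperbolic circles and focus-focus points. Their two-dimensional orbits are cylinders.

**Lemma 2** (compare [Z1, Theorem 4.1]). *Near a leaf $L$ of the third kind, the fibration is defined by integrals $(J,H)$ vanishing on $L$, where $J$ generates an effective circle action. The germ of $J$ is unique up to sign. The action is locally free except at focus-focus points.*

*Proof.* Near a compact part of a cylinder, the action integral over its primitive loop generates a free circle action. Up to sign, it is the only effective Hamiltonian circle action preserving the leaves there, because the cylinder has period group $\mathbb Z$.

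The normal forms give circle actions near the singular orbits, and these are free away from those orbits. So all these actions agree up to sign on overlaps. Along $L$ their generators are $X_w$, with $w\ne0$ constant up to sign. We can therefore match the signs. Take $H=u\cdot F$ with $u$ independent of $w$. ∎

By (1), two systems of local integrals satisfy $dF'=C\,dF$ with $C$ invertible and constant on leaves. The signs of $\det C$ define a double cover of $M$, to which the fibration lifts. If this cover is connected and $\sigma(M)>0$, the cover has signature at least two, which Theorem A excludes. It thus suffices to prove Theorem A when all $\det C$ can be chosen positive. We assume this.

Let $B$ be the leaf space. We use the same name for a subset of $B$ and its preimage in $M$. The regular part of $B$ is an oriented integral affine surface. Its tangent space at a torus $\mathbb T$ is $H^1(\mathbb T;\mathbb R)$, and parallel vector fields are the locally constant classes. Wherever a function $J$ has been specified, we call $\ker dJ$ *horizontal*.

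## 3. Two deformations with $J$ fixed

We use two results of [LP, §§2.1 and 7.2]. Where the circle action is free, a singular point of $(J,H)$ is non-degenerate exactly when it is a Morse point of the reduced Hamiltonian, and it has the same type. Also, if
$$J=\tfrac12(|z_1|^2-|z_2|^2),\qquad H=\mu_1\operatorname{Re}(z_1z_2)+\mu_2|z_1|^2+\mu_3|z_2|^2+O(3)$$
commute and $|\mu_2+\mu_3|<|\mu_1|$, then the origin is a focus-focus point.

**Removing elliptic-elliptic points.** Near such a point, the leaves are the levels of $(|z_1|,|z_2|)$. Take $J$ as above and put $\zeta=z_1z_2$. The map $(J,\zeta):\mathbb C^2\to\mathbb R\times\mathbb C$ is the quotient by the circle action, and it is a submersion away from $0$.

Let $\eta(J,\zeta)$ be a real cutoff with small support, equal to $1$ near $0$. Put
$$H_\varepsilon=|\zeta-\varepsilon\,\eta(J,\zeta)|^2 .$$
Away from the origin, $(J,H_0)$ is non-degenerate and defines the old fibration.

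For small $\varepsilon>0$, each map $\zeta\mapsto\zeta-\varepsilon\eta(j,\zeta)$ is a diffeomorphism. So the reduced Hamiltonians have only non-degenerate minima. Near the origin,
$$H_\varepsilon=\varepsilon^2-2\varepsilon\operatorname{Re}(z_1z_2)+O(4),$$
so the origin is now a focus-focus point. The leaves are unchanged outside a small ball. This is the nodal trade of [Z2, Sy], realized by a cut-off version of the system in [Au].

**Isolating focus-focus points.** Suppose a leaf $L$ contains focus-focus points. Replace its integrals $(J,H)$ by $(J,H+\varepsilon\eta)$. Here $\eta$ is invariant, is supported near those points, and takes distinct nonzero constant values in smaller neighbourhoods of them.

Since $dJ\wedge dH\ne0$ on the support of $d\eta$, no new singular point appears for small $\varepsilon$. The hyperbolic circles on $J=0$ keep the value $H=0$. So each focus-focus point becomes the only singular point of its leaf.

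After these deformations, $E$ is embedded. Each leaf of the third kind is either a *node*, which is a once-pinched torus, or a *wall leaf*, whose singular set consists of hyperbolic circles. Let $n$ be the number of nodes.

## 4. Cutting up the base

Curves of critical values may meet in complicated closed sets. We enclose all such behaviour in finitely many pieces.

**Boxes.** Let $L$ be a wall leaf with integrals $(J,H)$. For $0<\delta\ll\epsilon\ll1$, take the component of $\{|J|\le\delta,\ |H|\le\epsilon\}$ containing $L$. This set, or its part over a closed subinterval of $J$-values, is a *box*. Its two extreme $J$-levels are its *ends*.

The function $J$ is a submersion on the box and on its boundary $|H|=\epsilon$. So all its $J$-levels are connected. Its singular set consists of finitely many cylinders, on which $H=h_i(J)$ with $|h_i|<\epsilon$.

Call $L$ *steady* if the $h_i$ coincide near $0$. Each nearby $J$-level then has just one critical level of $H$, and that level is connected. Thus steadiness means that the singular circles of $L$ stay on a common leaf as $J$ varies. It is an open condition and does not depend on $H$. Near a steady leaf, $B$ is the product of an interval and a star-shaped graph.

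The non-steady leaves in a box lie over the boundaries of the closed sets $\{h_i=h_j\}$. Their $J$-values are therefore nowhere dense.

**Collars.** Near a component of $E$, the elliptic functions $(x^2+y^2)/2$ of the different charts agree. Indeed, each is the unique non-negative integral that vanishes on $E$ and generates an effective $2\pi$-periodic flow. Call this function $J$. A small neighbourhood $\{J\le\delta\}$ is a *collar*. By uniqueness in Lemma 2, its circle action agrees up to sign with that of any wall leaf in it.

**Hubs.** Let $\Lambda$ be a saddle leaf, with $F(\Lambda)=0$. Its *hub* $N$ is the component of $\{|F|\le r\}$ containing $\Lambda$. We take $r$ small, in particular small enough for §5. By (2), the curves of critical values are nearly radial. So $\partial N$ is smooth and transverse to $Y$.

Choose the collars and hubs to be disjoint, with only steady wall leaves on their boundaries. This is possible because the excluded values of $\delta$ and $r$ are nowhere dense. The non-steady wall leaves outside them form a compact set $K$.

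**Lemma 3.** *The set $K$ lies in the interiors of finitely many disjoint boxes that miss the collars and hubs.*

*Proof.* Each leaf of $K$ lies inside an arbitrarily small box whose boundary misses $K$. Take a finite cover $V_1,V_2,\dots$ by such boxes. The sets
$$K_i=(K\cap V_i)\setminus(V_1\cup\dots\cup V_{i-1})$$
are compact and disjoint. So they have disjoint open neighbourhoods $O_i\subset V_i$.

Each $J$-level of $V_i$ contains finitely many leaves of $K_i$. These lie in disjoint boxes in $O_i$ over a common interval. After shrinking the interval, these boxes contain all of $K_i$ over it.

The set $J(K_i)$ is compact and nowhere dense. It is therefore covered by the interiors of finitely many disjoint closed subintervals of such intervals. Restrict the boxes to these subintervals. ∎

The wall leaves outside the interiors of the boxes, collars and hubs are steady. They form a compact one-manifold, whose components we call *edges*. The function $J$ is a local coordinate on each edge.

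Thicken the edges slightly. Remove the thickened edges, boxes, collars and hubs from $B$, and take the closure. The result is a compact surface consisting of regular leaves and nodes. Its components are the **faces**.

The boundary of a face consists of four kinds of pieces.

- A **side** runs along edges and along the parts $|H|=\epsilon$ of boxes. We widen the thickened edges near the boxes so that sides are transverse to the horizontal.
- A **flip** is a horizontal segment joining two thickened edges, possibly the same one. It lies on an end of a box or on the boundary of a collar.
- A **corner** is an arc on the boundary of a hub.
- A **rim** is the whole boundary of a collar containing no wall leaves.

Orient the boundary with the face on its left. At a flip, the boundary arrives at a box or collar along one edge, turns left twice, and leaves along the next edge.

Deleting the corners cuts the boundary into **chains**, which are arcs or circles. Along each chain, $dJ$ is defined up to sign.

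**Lemma 4.** $3\sigma(M)=E\cdot E-2n$.

*Proof.* Let $n_{eh}$ and $n_{hh}$ count the elliptic-hyperbolic and hyperbolic-hyperbolic points. All crossings of $E\cup Y$ are positive, so Lemma 1 gives
$$c_1^2=E\cdot E-2n_{eh}+2n_{hh}.$$

We compute $\chi(M)$ from the decomposition. The faces contribute $n$. The boxes, thickened edges and interfaces are fibred by circles or tori, and contribute $0$. The collars contribute $\chi(E)=-n_{eh}$, because the foliation of $E$ has only saddles.

On a small hub, a generic field $X_u$ is tangent to the boundary. It vanishes only at the hyperbolic-hyperbolic points, each with index $+1$. So the hubs contribute $n_{hh}$.

Thus $\chi(M)=n-n_{eh}+n_{hh}$. Now use $3\sigma=c_1^2-2\chi$. ∎

If a face has no boundary, it is all of $B$. Then $E$ is empty and Theorem A follows. We assume from now on that all faces have boundary.

## 5. Convexity at the corners

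We define a field of directions $\lambda$ along the boundary of each face. On a side, it is horizontal and points into the face. On a flip, it makes a counterclockwise half-turn. On a rim, it is the tangent direction. Turning is measured in a parallel frame. The next lemma defines $\lambda$ on corners.

**Lemma 5.** *Suppose the hubs are small enough. Each wall leaf $L$ on the boundary of a hub has a neighbourhood carrying a class $\theta_L\in H^1(\,\cdot\,;\mathbb R)$ equal to $1$ on a generic circle orbit. The classes can be chosen, and $\lambda$ extended over the corners, so that the following hold for a corner running from $L_0$ to $L_1$.*

1. *The field $\lambda$ turns counterclockwise through an angle in $(0,\pi]$.*
2. *The field $\lambda$ is homotopic to the inward normal, through fields that point inward on the adjacent sides.*
3. *The sector swept by $\lambda$ contains a ray of each of the lines $\mathbb R\theta_{L_0}$ and $\mathbb R\theta_{L_1}$. If the sector is a half-plane, these two lines coincide.*

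*Proof.* Let $N$ be the hub of a saddle leaf $\Lambda$. We use $F$ as a coordinate on the regular part of its base.

Let $\mathcal V$ be the finite set of unit vectors proportional to covectors of hyperbolic blocks along $\Lambda$. For $v\in\mathcal V$, let $G_v\subset\Lambda$ be the set of points having a block with covector in $\mathbb Rv$. Let $Y_v$ be the part of $Y\cap N$ that continues these blocks. It is embedded, since two blocks at one point have independent covectors.

*Step 1: cohomology classes.* In each chart centred on $G_v$, write the block as $q_v=xy$, choosing its sign so that $X_v$ expands $x$. Near $G_v$, the set $\{xy=0\}$ is the union of the local leaves meeting $Y_v$. So this set, its two branches, and the sign of $q_v$ do not depend on the chart.

Patch the functions $x^2-y^2$ by a partition of unity to obtain a function $\rho_v$ near $G_v$. Use a single chart near each hyperbolic-hyperbolic point, and arrange that $\rho_{-v}=-\rho_v$. Then $\rho_v\ne0$ on $\{xy=0\}\setminus Y_v$. Moreover, in a fixed neighbourhood of $G_v$,
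$$X_u\rho_v\ \ge\ c\,\operatorname{dist}(\cdot,Y_v)^2\qquad\text{for all $u$ near $v$,}$$
with $c>0$. This holds in each chart by (1). The terms coming from the partition of unity are negligible because $X_v$ vanishes on $G_v$.

Put $Z_v=\{\rho_v=0\}\cap(N\setminus Y_v)$. On $\Lambda$, the function $\rho_v$ vanishes only on $G_v$. Hence $Z_v$ shrinks to $G_v$ as $r\to0$, and it is a properly embedded co-oriented hypersurface of $N\setminus Y_v$. Let $\alpha_v=-\alpha_{-v}\in H^1(N\setminus Y_v)$ be its dual class.

On a regular torus $\mathbb T\subset N$, regard $\alpha_v$ as a tangent vector to $B$. Then $\alpha_v\cdot u$ is a positive multiple of the flux of $X_u$ across $Z_v\cap\mathbb T$. So
$$\alpha_v\cdot u>0\ \text{ for all $u$ near $v$, whenever $Z_v$ meets $\mathbb T$.} \tag{3}$$

Let $v,v'$ be independent. Then $Z_v$ and $Z_{v'}$ meet only near hyperbolic-hyperbolic points. There (1) and (2) give $(d\rho_v\wedge d\rho_{v'})(X_v,X_{v'})>0$. All intersections on $\mathbb T$ thus have the same sign, and
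$$\det(\alpha_v,\alpha_{v'})\det(v,v')\ge0. \tag{4}$$
The inequality is strict if $Z_v\cap Z_{v'}$ meets $\mathbb T$.

It is strict for at least one pair on every $\mathbb T$. Indeed, every orbit in $\Lambda$ accumulates at a hyperbolic-hyperbolic point. By compactness, $\mathbb T$ passes near such a point. Its local leaf there contains a point with $|x_1|=|y_1|$ and $|x_2|=|y_2|$.

*Step 2: ordering the classes.* Let $\gamma$ be a component of the set of regular leaves in $\partial N$. Along $\gamma$, the curves $Z_v\cap\mathbb T$ move by isotopy, and $q_v$ does not vanish on them.

Call $v$ *inner* if $q_v>0$ on one of these curves. If $\alpha_v\ne0$ along $\gamma$, then $v$ or $-v$ is inner. By (2),
$$v\cdot F\ge-o(r)\quad\text{along $\gamma$, for every inner }v. \tag{5}$$

In particular, $\gamma$ is not closed. As part of the boundary of a face, it is traversed clockwise. Let the polar angle of $F$ decrease along it from $\psi_0$ to $\psi_1$.

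At each end, the tori accumulate on a singular circle of $L_i$ through a quadrant of its normal form. Choose $v_i\in\mathcal V$ so that the circle lies in $Y_{v_i}$ and $q_{v_i}>0$ on this quadrant. Then $v_i$ is inner. By (2), it is tangent to $\gamma$ at that end up to an error $o(1)$, and it points into $\gamma$. So we may write
$$\arg v_0=\psi_0-\tfrac\pi2+o(1),\qquad \arg v_1=\psi_1+\tfrac\pi2+o(1).$$
By (5), every inner $v$ has an argument satisfying
$$\arg v_0\le\arg v\le\arg v_1\le\arg v_0+\pi .$$
The errors $o(1)$ have disappeared because $\mathcal V$ is finite.

By (3), we can choose $\arg\alpha_v$ at distance less than $\pi/2$ from $\arg v$. Suppose that $v,v'$ are inner and $0<\arg v'-\arg v<\pi$. Then $\arg\alpha_{v'}-\arg\alpha_v$ lies in $(-\pi,2\pi)$, and hence in $[0,\pi]$ by (4). If $\arg v'-\arg v=\pi$, this difference is exactly $\pi$.

So all inner classes lie in the counterclockwise sector from $\alpha_{v_0}$ to $\alpha_{v_1}$. Its angle is at most $\pi$. The angle is positive, since two inner classes are independent.

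*Step 3: the field $\lambda$.* Let $L\subset\partial N$ be a wall leaf, and let $w$ be the class of a generic circle orbit near $L$. If $L$ meets $Y_v$, then $\alpha_v(w)=0$. Indeed, $w$ is represented by an orbit in $\{xy=0\}\setminus Y_v$, which misses $Z_v$.

Thus $\alpha_{v_i}$ is horizontal near $L_i$. The inward normal of the adjacent side is $v_i+o(1)$, so $\alpha_{v_i}$ points into the face by (3). Let $\lambda$ sweep the sector from $\alpha_{v_0}$ to $\alpha_{v_1}$. This proves assertion 1.

Across the corner, the argument of the inward normal goes from $\psi_0-\pi/2$ to $\psi_1+\pi/2$, up to $o(1)$. The argument of $\lambda$ goes from $\arg\alpha_{v_0}$ to $\arg\alpha_{v_1}$. Our choice of these arguments proves assertion 2.

*Step 4: the classes $\theta_L$.* Define
$$\theta_L=\sum_{v\in\mathcal V}\alpha_v(w)\,\alpha_v\ \Big/\ \sum_{v\in\mathcal V}\alpha_v(w)^2 .$$
The denominator is nonzero, because the $\alpha_v$ span $H^1(\mathbb T;\mathbb R)$. Only those $v$ with $Y_v\cap L=\emptyset$ contribute. So $\theta_L$ is a class on a full neighbourhood of $L$, and $\theta_L(w)=1$.

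Let $w_i$ be the orbit class at $L_i$. The line $\mathbb R\alpha_{v_i}$ annihilates $w_i$ and bounds the sector. So the numbers $\alpha_v(w_i)$, for inner $v$, are all non-negative or all non-positive. Hence one of $\pm\theta_{L_i}$ lies in the sector. If the sector is a half-plane, then $w_1=\pm w_0$, and so $\theta_{L_1}=\pm\theta_{L_0}$ along $\gamma$. This proves assertion 3. ∎

## 6. The holonomy of a face

The group $SL_2(\mathbb Z)$ acts on the circle of directions $\mathbb R/2\pi\mathbb Z$. Let $\Gamma$ be the group of all lifts of these maps to $\mathbb R$. It is the braid group on three strands.

The half-turn $R(x)=x+\pi$ is central in $\Gamma$. Let $t\in\Gamma$ be the lift of $\left(\begin{smallmatrix}1&-1\\0&1\end{smallmatrix}\right)$ that has fixed points. Then
$$x\le t(x)<x+\pi,$$
with equality on the left exactly for $x\in\pi\mathbb Z$. The abelianization $\deg:\Gamma\to\mathbb Z$ satisfies $\deg t=1$ and $\deg R=6$.

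Let $U$ be a face with $n(U)$ nodes. A trivialization of $TU$ lifts its holonomy to $\Gamma$. The counterclockwise holonomy around a node is conjugate to $t$. This is the standard focus-focus monodromy [Sy, LS]. The lift has fixed points because the invariant direction $\ker dJ$ extends over the node. (The sign can be checked in the first model of §3. There the holonomy fixes $(1,1)$ and takes $(0,-1)$ to $(1,0)$.)

Suppose $U$ has genus $g$ and boundary holonomies $h_1,\dots,h_k$. With a suitable common base point,
$$P:=t_1\cdots t_{n(U)}=h_1\cdots h_k\cdot(\text{$g$ commutators}), \tag{6}$$
where each $t_i$ is conjugate to $t$. Thus $P\ge\mathrm{id}$, and $P$ fixes a point only if every $t_i$ fixes it.

Let $d_i$ be the winding number of $\lambda$ on the $i$-th boundary component. Since $\lambda$ is homotopic to the normal field, $\sum d_i=\chi(U)$. Put $b_i=R^{2d_i}h_i^{-1}$.

In a parallel frame, the angle of $\lambda$ is non-decreasing. During one circuit it goes from its initial value $x_i$ to $b_i(x_i)$. If the component has $\phi_i$ flips, then
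$$b_i(x_i)\ge x_i+\pi\phi_i,\quad\text{with equality exactly when it has no corners.} \tag{7}$$

We will also use the following observation.

$(*)$ *Suppose the whole holonomy of $U$ fixes a horizontal direction. Then the corresponding form $dJ$ extends to a closed form on $U$, so its integral over $\partial U$ is zero.*

Indeed, $dJ$ extends as a parallel form away from the nodes. Near a node it equals, up to sign, the differential of the generator of that node's circle action.

**Lemma 6.** *Every face is either a disc with at most two flips or an annulus with no flips. A disc with two flips has no corners, and $J$ varies by the same amount along its two sides.*

*Proof.* We use the argument of Milnor and Wood [Wo]. The translation number $\tau(h)=\lim h^j(0)/j$ is monotone and conjugation invariant. For maps commuting with $R$, it satisfies $\tau(hh')\le\tau(h)+\tau(h')+\pi$. By (7), $\tau(h_i)\le2\pi d_i-\pi\phi_i$.

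Suppose $U$ is not a disc. Write each commutator in (6) as a product of two elements with opposite translation numbers. Then $P=a_1\cdots a_l$ with $l=2-\chi(U)\ge2$. Since $P\ge\mathrm{id}$, we have $a_1^{-1}\le a_2\cdots a_l$. Therefore
$$0\le\sum\tau(a_j)+(l-2)\pi\le\pi\Big(\chi(U)-\sum\phi_i\Big).$$
So $U$ is an annulus with no flips.

For a disc, $b_1=R^2P^{-1}\le R^2$. By (7), there are at most two flips. If there are two, there are no corners and $P$ fixes the horizontal direction. Now apply $(*)$. ∎

## 7. Distributing $E\cdot E$ among the faces

A *route* is a path along edges and through boxes. When it enters a box at one end, it may leave by any edge at the other end. It stops on reaching a collar or a hub. Its *length* is the total variation of $J$.

A directed edge $e$ is *grounded* if some route beginning with $e$ ends at a collar. Let $\ell(e)$ be the least length of such a route.

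**Lemma 7.** *If $e$ is grounded, then every maximal route beginning with $e$ ends at a collar and has length $\ell(e)$.*

*Proof.* There are finitely many directed edges, so we can use induction on $\ell(e)$. The claim is clear if $e$ ends at a collar.

Otherwise $e$ enters a box, and a shortest route leaves the opposite end by an edge $e_1$. The claim holds for $e_1$. It suffices to show that every edge $e_2$ leaving this end is grounded, with $\ell(e_2)=\ell(e_1)$. The end is connected, so any two of its edges are linked by a sequence of flips. We may therefore assume that a single flip joins $e_1$ to $e_2$.

Starting from that flip, follow the boundary of its face along $e_1$. We are following a route, so by induction we reach a flip before reaching any corner. There are two cases.

- We reach a different flip. By Lemma 6, the side along $e_2$ arrives at that same flip, after the same length.
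- We return to the original flip. Then the reversed route begins with $e_2$ and also returns to it.

In both cases, two routes of equal length, beginning with $e_1$ and $e_2$, arrive at the same collar or at the same end of a box. So $e_2$ is grounded and $\ell(e_2)\le\ell(e_1)$. Equality follows from the choice of $e_1$. ∎

Let $\Omega$ be the union of the collars, the thickened edges that are grounded in some direction, and the boxes these edges meet.

By Lemma 7, every edge meeting a box of $\Omega$ belongs to $\Omega$. So each chain either lies in $\partial\Omega$ or misses $\Omega$. A chain in $\partial\Omega$ that is not a rim runs along a grounded edge. Following it in the grounded direction leads to a flip. Thus:
$$\text{every chain in $\partial\Omega$ is a rim or contains a flip.} \tag{8}$$

On $\Omega\setminus E$ we have a locally free circle action, defined locally up to sign. Choose a connection form $\theta$ for it, defined up to the same sign, with integral $1$ on generic orbits. Near each leaf $L$ where an edge of $\Omega$ meets a hub, take $\theta$ closed and in the class $\theta_L$. This can be arranged by averaging and a partition of unity.

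The restriction of $\theta$ to each regular torus is closed. Along a chain $\gamma\subset\partial\Omega$, take oriented integral affine coordinates with $J$ as the second coordinate. The class of $\theta$ is then a vector $(a,1)$. Define the **shear** of the chain by
$$s(\gamma)=-\int_\gamma da .$$

**Lemma 8.** $E\cdot E=\sum_{\gamma\subset\partial\Omega}s(\gamma)$.

*Proof.* The form $\theta\wedge d\theta$ is globally defined on $\Omega\setminus E$. It is closed, because $d\theta$ is basic and the orbit space has dimension three. Apply Stokes' theorem to $\Omega$ minus a thin invariant tube around $E$.

The parts of the boundary lying on hubs contribute $0$, since $d\theta=0$ there.

On the circle bundle around $E$, oriented as the boundary of the tube, the integral is $-E\cdot E$. So this part contributes $+E\cdot E$.

Over a chain, use action-angle coordinates with angles $\varphi_1,\varphi_2$ modulo $1$. The symplectic orientation is opposite to the product orientation of base and fibre. Also, $\gamma$ is oriented opposite to the boundary of $\Omega$ in $B$. The two signs cancel, and the contribution is
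$$\int_{\gamma\times\mathbb T}da\wedge d\varphi_1\wedge d\varphi_2=-s(\gamma).$$
The contributions sum to zero. ∎

We record two formulas for the shear.

Suppose $\gamma$ is an arc. In the parallel frame above, let $\beta_0,\beta_1\in(0,\pi)$ be the initial and final angles of the line $\mathbb R\theta$. Then
$$s(\gamma)=\cot\beta_0-\cot\beta_1 . \tag{9}$$

Suppose $\gamma$ is closed and has $\phi$ flips. Its map $b$ takes the horizontal angle $0$ to $\phi\pi$. It also takes the line through $(a,1)$ to the line through $(a-s(\gamma),1)$. Hence
$$b=R^{\phi}\,t^{\,s(\gamma)} . \tag{10}$$

## 8. Proof of Theorem A

For a face $U$, let $s(U)$ be the sum of the shears of its chains that lie in $\partial\Omega$. Lemmas 4 and 8 give
$$3\sigma(M)=\sum_U\big(s(U)-2n(U)\big). \tag{11}$$

**Proposition 9.** *We have $s(U)\le2n(U)$, unless $U$ is a disc with three nodes bounded by a rim.*

*Proof.* We may assume that some chain of $U$ lies in $\partial\Omega$. By Lemma 6, there are three cases.

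**Case 1: $U$ is an annulus.** There are no flips, so by (8) its chains in $\partial\Omega$ are rims. We are done unless one of them, say the first boundary component, has shear $s>0$. Then (6) and (10) give
$$b_2^{-1}=t^sP\ge\mathrm{id}.$$

Compare this with (7). The second component has no corners, and its horizontal direction is fixed by $t^s$ and by every $t_i$. So $(*)$ applies, with the same form $\pm dJ$ on both components.

The integral of $dJ$ over the first component is zero. So its integral over the second is zero too, and the second cannot be a closed side. It is therefore a rim. Now $b_2=t^{-s-n(U)}$, and (10) gives $s(U)=-n(U)$.

**Case 2: $U$ is a disc without corners.** Let it have $\phi$ flips. By (10), $R^2P^{-1}=R^\phi t^{s(U)}$. Taking degrees, and evaluating at $0$, gives
$$s(U)=12-6\phi-n(U),\qquad P(0)=(2-\phi)\pi .$$
Each $t_i$ moves points by less than $\pi$.

- If $\phi=2$, then $s(U)=-n(U)$.
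- If $\phi=1$, then $n(U)\ge2$, so $s(U)=6-n(U)\le2n(U)$.
- If $\phi=0$, the boundary is a rim by (8), and $n(U)\ge3$. So $s(U)=12-n(U)\le2n(U)$ unless $n(U)=3$.

**Case 3: $U$ is a disc with corners.** By Lemma 6 and (8), there is exactly one flip. The chain $\gamma$ containing it is the only chain of $U$ in $\partial\Omega$.

Choose a parallel frame in which $\lambda$ goes from angle $0$ to angle $\pi$ along $\gamma$. Continue this frame along the boundary in both directions. One circuit acts on angles by $b=R^2P^{-1}$.

By Lemma 5, the corner after $\gamma$ sweeps through the angle $\pi+\beta_1$. The corner before $\gamma$ sweeps through $\beta_0-\pi$. One circuit later, that same corner sweeps through
$$b(\beta_0-\pi)=\pi+P^{-1}(\beta_0)\le\pi+\beta_0 .$$

Suppose there are at least two corners. Since $\lambda$ is monotone, $\pi+\beta_1\le b(\beta_0-\pi)$. Hence $\beta_1\le\beta_0$, and $s(U)\le0$ by (9).

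Suppose there is one corner, and its angle is $\pi$. Then Lemma 5 gives $\pi+\beta_1=b(\beta_0-\pi)$, and again $s(U)\le0$.

Finally, suppose there is one corner, and its angle is less than $\pi$. It sweeps the interval $[\pi,b(0)]$, with $\pi<b(0)<2\pi$. So $0<P(0)<\pi$, and in particular $n(U)\ge1$. This interval contains both $b(\beta_0-\pi)$ and $\pi+\beta_1$. Therefore
$$\beta_0\ge P(0),\qquad \beta_1\le P^{-1}(\pi)<\pi .$$
Let $(p_{ij})\in SL_2(\mathbb Z)$ be the matrix of $P$. Since $0<P(0)<\pi$, the integer $p_{21}$ is at least $1$. By (9),
$$s(U)\le\cot P(0)-\cot P^{-1}(\pi)=\frac{p_{11}+p_{22}}{p_{21}} .$$

We claim that the trace is at most $2$. Otherwise the matrix is hyperbolic with positive eigenvalues. Since $x\le P(x)<x+2\pi$ for all $x$, its eigendirections are fixed points of $P$. The derivative of $P$ there is not $1$, which contradicts $P\ge\mathrm{id}$. Thus $s(U)\le2\le2n(U)$. ∎

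If no face is exceptional, (11) gives $\sigma(M)\le0$.

If some face is exceptional, its union with the adjacent collar is open and closed in $B$, and so is all of $B$. The fibration is then almost toric over a disc, with three nodes and no vertices. By [LS, Table 1], $M$ is diffeomorphic to $\mathbb{CP}^2$. Since $Y$ is empty, Lemma 1 gives $c_1\cdot[\omega]=\int_E\omega>0$. This proves Theorem A. ∎

## 9. Proofs of Corollary B and Theorem C

*Proof of Corollary B.* The congruence holds for every closed almost complex four-manifold. The other condition is necessary by Theorem A.

Conversely, the toric system on $\mathbb{CP}^2$ realizes $(3,1)$. A pair of Morse functions gives a non-degenerate system on a product of surfaces $\Sigma_g\times\Sigma_h$, and this system has elliptic-elliptic points.

Near such a point, $F$ is a local diffeomorphism composed with the toric momentum map $(q_1,q_2)$. So $F$ induces a non-degenerate system on a small toric blowup, which again has elliptic-elliptic points. After $k$ blowups,
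$$\sigma=-k,\qquad \chi+\sigma=4(g-1)(h-1).$$
As $g,h,k\ge0$ vary, these give all the remaining pairs. ∎

*Proof of Theorem C.* We use induction on $m$, and we may assume that $M$ is connected. If $m=2$, then $\sigma>0$ and $c_1\cdot[\omega]<0$. So Theorem A excludes a non-degenerate fibration.

Let $m>2$, and suppose that $M$ has one. By Lemma 1,
$$\int_E\omega^{m-1}-\int_Y\omega^{m-1}=-\kappa\int_M\omega^m<0 .$$
So $Y$ is nonempty. Its normal bundle has zero real Euler class, so $c_1(Y)$ and $p_1(Y)$ are the pullbacks of $c_1(M)$ and $p_1(M)$. Thus $Y$ satisfies the hypotheses in dimension $2m-2$.

It remains to give $Y$ a non-degenerate fibration. Take as leaves the components of the preimages of the leaves of $M$. Along one of them, the covector of the distinguished hyperbolic block is constant up to sign. After a linear change of $F$, its last coordinate is nonzero near that leaf.

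In each chart, number the distinguished block last. The last diagonal entry of $A^{-1}$ is then nonzero. So the upper left $(m-1)\times(m-1)$ submatrix $A'$ of $A$ is invertible. On $Y$, equation (1) becomes
$$d(f_1,\dots,f_{m-1})=A'\,d(q_1,\dots,q_{m-1}).$$
Hence $(f_1,\dots,f_{m-1})$ is a non-degenerate integrable system on $Y$ near the leaf, with the required leaves. This contradicts the induction hypothesis.

For a ball quotient, Hirzebruch proportionality [Hi] gives $c(M)=(1-x)^{m+1}$, where $x$ is a positive multiple of the Kähler class. So $c_1=-(m+1)x$ and $p_1=(m+1)x^2$, as required. ∎

## References

- [Au] D. Auroux, *Mirror symmetry and T-duality in the complement of an anticanonical divisor*, J. Gökova Geom. Topol. 1 (2007).
- [El] L. H. Eliasson, *Hamiltonian systems with Poisson commuting integrals*, thesis, Stockholm, 1984; see also Comment. Math. Helv. 65 (1990).
- [Fo] A. T. Fomenko, *Symplectic Geometry*, Gordon and Breach, 1988.
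- [Hi] F. Hirzebruch, *Automorphe Formen und der Satz von Riemann–Roch*, Symposium Internacional de Topología Algebraica, 1958.
- [HP] S. Hohloch, J. Palmer, *Extending compact Hamiltonian $S^1$-spaces to integrable systems with mild degeneracies in dimension four*, arXiv:2105.00523.
- [KPP] D. M. Kane, J. Palmer, Á. Pelayo, *Minimal models of compact symplectic semitoric manifolds*, J. Geom. Phys. 125 (2018).
- [LP] Y. Le Floch, J. Palmer, *Families of four-dimensional integrable systems with $S^1$-symmetries*, arXiv:2307.10670.
- [LS] N. C. Leung, M. Symington, *Almost toric symplectic four-manifolds*, J. Symplectic Geom. 8 (2010); arXiv:math/0312165.
- [MT] B. Moishezon, M. Teicher, *Simply-connected algebraic surfaces of positive index*, Invent. Math. 89 (1987).
- [MZ] E. Miranda, N. T. Zung, *Equivariant normal form for nondegenerate singular orbits of integrable Hamiltonian systems*, Ann. Sci. École Norm. Sup. 37 (2004).
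- [Os] A. A. Oshemkov, *The topology of the set of singularities of an integrable Hamiltonian system*, Dokl. Math. 82 (2010).
- [PRV] B. Poonen, F. Rodriguez-Villegas, *Lattice polygons and the number 12*, Amer. Math. Monthly 107 (2000).
- [Sm] I. Smith, *Torus fibrations on symplectic four-manifolds*, Turkish J. Math. 25 (2001).
- [Sy] M. Symington, *Four dimensions from two in symplectic topology*, Proc. Sympos. Pure Math. 71 (2003); arXiv:math/0210033.
- [VW] S. Vũ Ngọc, C. Wacheux, *Smooth normal forms for integrable Hamiltonian systems near a focus-focus singularity*, Acta Math. Vietnam. 38 (2013).
- [Wo] J. W. Wood, *Bundles with totally disconnected structure group*, Comment. Math. Helv. 46 (1971).
- [Z1] N. T. Zung, *Symplectic topology of integrable Hamiltonian systems, I*, Compositio Math. 101 (1996); arXiv:math/0106013.
- [Z2] N. T. Zung, *Symplectic topology of integrable Hamiltonian systems, II*, Compositio Math. 138 (2003).
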